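\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Common tame covers of affine curves over $\overline{\F}_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We prove, for every prime $p$, that any two affine hyperbolic curves over $\overline{\F}_p$ have a common finite \'etale cover which is tamely ramified at infinity over both of them. We deduce that all these curves have the same tame universal cover and commensurable tame fundamental groups. Moreover, an affine hyperbolic curve in characteristic $p$ is defined over $\overline{\F}_p$ if and only if it shares a tame cover with $\PP^1\setminus\{0,1,\infty\}$.
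\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

Fix a prime $p$ and an algebraic closure $k$ of $\F_p$. Curves will be smooth and connected. Write a curve $U$ over $k$ as $U=X\setminus S$, with $X$ projective of genus $g$ and $S$ finite, and set
\[
  \chi(U):=2g-2+|S|.
\]
The curve $U$ is \emph{hyperbolic} if $\chi(U)>0$. A \emph{tame cover} of $U$ is a finite \'etale morphism of curves $V\to U$ which is at most tamely ramified over $S$. Two curves $U,U'$ are \emph{isogenous} if there are finite \'etale morphisms of curves
\[
  U\longleftarrow V\longrightarrow U',
\]
and \emph{tamely isogenous} if both morphisms can be taken to be tame covers.

In characteristic $0$ the two notions agree, and isogenies are rare. By a theorem of Mochizuki, a hyperbolic curve is isogenous to only finitely many curves of a given type $(g,|S|)$, cf.\ \cite[Theorem A]{Moc}. In characteristic $p$ affine curves have many wildly ramified covers, and Tamagawa has shown that any two affine curves over $k$ are isogenous, cf.\ \cite{TamKok}, \cite{TamCorr}.\footnote{We quote this result from memory. It is not used below.} Tame covers, on the other hand, lift to characteristic $0$, and a curve has only finitely many of each degree. The counterpart of Mochizuki's theorem is thus the problem of determining the \emph{tame} isogeny classes. We solve it for all affine curves over $k$.

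\begin{theorem}[{cf.\ Theorem \ref{thm:main} and Corollary \ref{cor:common}}]
  \label{thm:intro}
  Every affine hyperbolic curve over $k$ is tamely isogenous to $\PP^1\setminus\{0,1,\infty\}$. Consequently, any two affine hyperbolic curves over $k$ are tamely isogenous.
\end{theorem}

There is no restriction on $p$, on the genus, or on the number and position of the punctures. In particular, the theorem applies to a curve of large genus with a single puncture. It can be read as a uniformization theorem: the tame universal cover of an affine curve $U$ over $k$ depends only on the sign of $\chi(U)$.

The closest earlier statement about tame covers that we know is the tame Belyi theorem. It is due to Sa\"idi for odd $p$ (\cite[Th\'eor\`eme 5.6]{Sai}) and to Sugiyama--Yasuda and Anbar--Tutdere for $p=2$ (\cite{SY}, \cite{AT}), and it was refined by Kedlaya--Litt--Witaszek (\cite{KLW}). It says that for each $X$ there is \emph{some} $S$ such that $X\setminus S$ is a tame cover of $\PP^1\setminus\{0,1,\infty\}$. Such a cover has degree $\chi(X\setminus S)$, so only finitely many curves of each type arise in this way. In Theorem \ref{thm:intro} the set $S$ is prescribed.

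Another related question, raised by Bogomolov--Tschinkel, concerns correspondences for which only one of the two morphisms is \'etale, cf.\ \cite{BT} and, for recent progress over $\overline{\mathbb{Q}}$, \cite{Buo}. General properties of \'etale correspondences are studied in \cite{Kri}. Our method needs at least one puncture, and it does not decide whether any two projective hyperbolic curves over $k$ are isogenous.

The proof has two main ingredients. The first says that, on the tower of tame covers, a line bundle of arbitrarily small positive degree has no $H^1$.

\begin{theorem}[{cf.\ Theorem \ref{thm:vanishing}}]
  \label{thm:intro-vanishing}
  Let $X$ be a projective curve over $k$, let $R\subseteq X$ be a finite set of at least three points, and let $\eps>0$. Then
  \[
    \varinjlim_{\pi\colon Z\to X} H^1\bigl(Z,\calO_Z(\lfloor \eps\,\pi^\ast R\rfloor)\bigr)=0,
  \]
  where $Z$ runs through the smooth compactifications of the tame covers of $X\setminus R$.
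\end{theorem}

This replaces the Riemann--Roch theorem, and it is the reason why the genus plays no role. The second ingredient consists of three explicit equations, of degrees $2q$, $q^2$ and $q$ for a power $q$ of $p$. Their coefficients are chosen first, and then $q$ is taken so large that the splitting fields become tame. The first equation removes zeros from an exact differential form, which is the essential difficulty for odd $p$. The second produces a tame \'etale map to $\mathbb{G}_m$, and the third a tame cover of $\PP^1\setminus \PP^1(\F_q)$.

Several of the tools have their origin elsewhere. The units that we use come from the theory of rank one shtukas of Drinfeld, Mumford, Thakur and Anderson (\cite{Dri}, \cite{Mum}, \cite{Tha}, \cite{And}). The twisted Cartier operators in the proof of Theorem \ref{thm:intro-vanishing} are those which define generalized Hasse--Witt invariants, cf.\ \cite{TamTame}. Producing \'etale covers from polynomials with invertible derivative goes back to Abhyankar (\cite{Abh}), and Tamagawa solved integrality problems on \'etale covers, without control at infinity, in \cite{TamSkolem}. Making a function tame by adding a $p$-th power to it is a device used in \cite{SY}.

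The paper is organized as follows. Section \ref{sec:units} constructs functions with prescribed divisors or prescribed boundary values. Section \ref{sec:cohomology} contains the proof of Theorem \ref{thm:intro-vanishing} and the approximation results that follow from it. In Section \ref{sec:exact} we find an exact differential without zeros on a tame cover of $U$, and in Section \ref{sec:maps} we turn it into a map to $\PP^1\setminus\{0,1,\infty\}$. The consequences are drawn in Section \ref{sec:classes}.

\section{Units on tame covers}
\label{sec:units}

Let $X$ be a projective curve over $k$ of genus $g$. The aim of this section is to construct functions on covers of $X$ whose zeros and poles are under control. We first fix some conventions.

\begin{definition}
  Let $R\subseteq X$ be finite. An \emph{$R$-cover} is a finite separable morphism $Z\to X$ of projective curves which is \'etale outside $R$ and at most tamely ramified over $R$.
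\end{definition}

We write $R_Z$ for the preimage of $R$ in $Z$. An $R_Z$-cover of an $R$-cover is an $R$-cover, and finitely many $R$-covers are dominated by a Galois one. Functions and differential forms are identified with their pullbacks. If $U=X\setminus S$ is affine and hyperbolic, then there are $S$-covers with $|S_Z|$ arbitrarily large: use \'etale covers of $X$ if $g>0$, and Kummer covers branched at two points if $g=0$. An $S$-cover of degree $d$ multiplies $\chi(U)$ by $d$.

For a point $z$ of a cover $Z$ let $\widehat{\calO}_z\subseteq K_z$ be the completed local ring and its fraction field, and let $e_z$ be the ramification index over $X$. For a function $f$ and a differential form $\omega$ we set
\[
  \nu_z(f):=\frac{\ord_z(f)}{e_z},\qquad \nu_z(\omega):=\frac{\ord_z(\omega)+1}{e_z}.
\]
These numbers lie in $\Z_{(p)}\cup\{\infty\}$, and they do not change on passing to a further tamely ramified cover. A non-constant $f\colon Z\to \PP^1$ is tamely ramified at $z$ if and only if $\nu_z(f-f(z))$, resp.\ $\nu_z(f)$ at a pole, lies in $\Z_{(p)}^\times$. In that case this number equals $\nu_z(df)$. A form is \emph{exact} if it is the differential of a rational function. If $\omega\neq 0$ is exact, then $\nu_z(\omega)\in\Z_{(p)}^\times$ for all $z$. For any form $\omega\neq 0$ on $X$ and $U=X\setminus S$ we have
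\begin{equation}
  \label{eq:degree}
  \sum_{s\in S}\nu_s(\omega)=\chi(U)-\deg\dv(\omega|_U).
\end{equation}

Tameness will be checked with the following standard criterion.

\begin{lemma}
  \label{lem:newton}
  Let $P=\sum a_lT^l$ be a polynomial over $k((t))$, and consider an edge of its Newton polygon lying over the interval $[i,j]$. Assume one of the following.
  \begin{enumerate}
  \item $p\nmid j-i$, and the edge contains no point $(l,\ord(a_l))$ with $i<l<j$.
  \item The edge is horizontal and its residual polynomial is separable.
  \end{enumerate}
  Then the $j-i$ roots of $P$ belonging to the edge lie in a tamely ramified extension of $k((t))$.
\end{lemma}
\begin{proof}
  Case (2) is Hensel's lemma. In case (1), adjoin $t^{1/(j-i)}$ and rescale $T$ to make the edge horizontal. The residual polynomial is then a binomial of degree prime to $p$.
\end{proof}

Suppose now that $X$ is defined over $\F_q$. We write $x^{(j)}$, $E^{(j)}$, $f^{(j)}$ for the conjugates of a point, a divisor and a function under the automorphism $c\mapsto c^{q^j}$ of $k$. Thus $f^{(1)}(s)=f(s)^q$ for $s\in X(\F_q)$. The next statement is Drinfeld's vanishing lemma, cf.\ \cite{Dri}, \cite{Mum}, \cite{And}. We include the short proof.

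\begin{lemma}
  \label{lem:drinfeld}
  Let $\infty\in X(\F_q)$ and $x\in X(k)\setminus\{\infty\}$. If $E$ is a divisor of degree $g-1$ with $E^{(1)}\sim E+x-\infty$, then $H^0(X,\calO(E))=0$.
\end{lemma}
\begin{proof}
  Choose $\varphi$ with $\dv(\varphi)=E^{(1)}-E+\infty-x$, and suppose that $0\neq f\in H^0(X,\calO(E))$. For $0\leq j\leq n$ the function $\varphi\varphi^{(1)}\cdots\varphi^{(j-1)}f^{(j)}$ is a section of $\calO(E+x+\dots+x^{(n-1)})$, and its order at $\infty$ is $\ord_\infty(f)+j$. This gives $n+1$ linearly independent sections. But for $n\geq g$ the space of sections has dimension $n$ by Riemann--Roch.
\end{proof}

\begin{proposition}
  \label{prop:shtuka}
  Let $\infty,s_1,\dots,s_r\in X(\F_q)$ be distinct, with $r\geq 2$. There are a finite \'etale cover $Y\to X$ and functions $f_1=1,f_2,\dots,f_r$ on $Y$ with the following properties.
  \begin{enumerate}
  \item Outside the fiber over $\infty$, the divisor of $f_i$ is the pullback of $s_1-s_i$.
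  \item Let $Z\to Y$ be obtained by adjoining roots $w_i$ of $w_i^{q-1}=f_i$, with $w_1=1$. At every point of $Z$ not lying over $\{\infty,s_1,\dots,s_r\}$, the values of $w_1,\dots,w_r$ are linearly independent over $\F_q$.
  \end{enumerate}
\end{proposition}
\begin{proof}
  Let $Y$ be a connected component of
  \[
    \{(x,L)\in X\times\Pic^g_X\ |\ L^{(1)}\cong L(x-\infty)\}.
  \]
  It is finite \'etale over $X$ because the Lang map $L\mapsto L^{(1)}\otimes L^{-1}$ is finite \'etale. Let $Y'\subseteq Y$ be the locus $x\neq \infty$. For $y=(x,L)\in Y'$ and $s\in X(\F_q)$, Lemma \ref{lem:drinfeld} shows that $L(-s)$ has no sections. Hence $h^0(L)=1$, and the effective divisor $V_y$ of $L$ avoids $X(\F_q)$.

  By cohomology and base change, the $V_y$ and the $V_y^{(1)}$ form relative effective divisors $V$ and $V^{(1)}$ on $X\times Y'$. Let $\Gamma$ be the graph of $Y'\to X$. The divisor
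  \[
    V^{(1)}-V+\{\infty\}\times Y'-\Gamma
  \]
  is principal on each fiber over $Y'$. Locally on $Y'$ it is therefore the divisor of a function $\varphi$, which is unique up to a unit on the base. Set $f_i:=\varphi(s_i,-)/\varphi(s_1,-)$. Among the four terms above only $\Gamma$ meets $\{s_i\}\times Y'$, and (1) follows.

  For (2), fix $y=(x,L)\in Y'$ with $x\notin\{s_1,\dots,s_r\}$, and normalize $\varphi=\varphi(-,y)$ by $\varphi(s_1)=1$. For $0\leq j<r$ put $\psi_j:=\varphi\varphi^{(1)}\cdots\varphi^{(j-1)}$. At any point over $y$ we have
  \[
    w_i^{q^j}=w_i\,\psi_j(s_i),\qquad w_i\neq 0.
  \]
  The $\psi_j$ are sections of $\calO(E')$ for $E':=V_y+x+\dots+x^{(r-2)}$, and they are linearly independent since $\ord_\infty(\psi_j)=j$. The support of $E'$ contains no $s_i$. The divisor $E:=E'-\sum s_i$ has degree $g-1$ and satisfies $E^{(1)}\sim E+x^{(r-1)}-\infty$. By Lemma \ref{lem:drinfeld}, no non-zero linear combination of the $\psi_j$ vanishes at all the $s_i$. Thus $\det(w_i^{q^j})\neq 0$, which implies (2).
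\end{proof}

Only the following consequences will be used.

\begin{corollary}
  \label{cor:units}
  Let $R\subseteq X$ be finite with $|R|\geq 2$.
  \begin{enumerate}
  \item If $|R|\geq 3$, then some $R$-cover carries a function $u$ with a pole of order prime to $p$, such that $u$ and $u-1$ are units outside $R$.
  \item Let $D$ be a divisor on $X\setminus R$, let $(a_r)_{r\in R}$ be real numbers with $\deg D+\sum a_r=0$, and let $\eps>0$. Then some $R$-cover carries a function $f$ whose divisor outside $R$ is the pullback of $D$, and such that $|\nu_z(f)-a_r|<\eps$ for all $z$ over $r\in R$.
  \item Let $F\subseteq X\setminus R$ be finite, let $c_s\in k^\times$ for $s\in F$, and let $N>0$. Then some $F$-cover carries a function $\theta$ which is a $p$-th power and a unit outside $R$, such that $\nu_z(\theta-c_s)>N$ for all $z$ over $s\in F$.
  \end{enumerate}
\end{corollary}
\begin{proof}
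  Choose $q$ such that $X$ and all the given points and elements of $k$ are defined over $\F_q$. For (1), apply Proposition \ref{prop:shtuka} to three points $\infty,s_1,s_2$ of $R$ and take $u=w_2$.

  For (2), apply Proposition \ref{prop:shtuka}(1) with $s_1$ in the support of $D$ and $s_2,\infty\in R$. Taking products, we find an \'etale cover $Y\to X$ and a function $f_0$ on $Y$ with the required divisor outside $R$. The real vector $(a_r-\ord_y f_0)_y$, indexed by the points $y\in R_Y$ with image $r$, has sum zero. As $\Pic^0_Y(k)$ is a torsion group, the divisors of units on $Y\setminus R_Y$ have finite index among the divisors of degree zero supported on $R_Y$. Their $\Z_{(p)}$-span is thus dense in the space of real vectors with sum zero. We can therefore take $f=f_0w^{1/m}$, with $w$ a suitable unit and $p\nmid m$.

  For (3) we may assume $F=\{s_1,\dots,s_r\}$ with $r\geq 2$. Take $\infty\in R$ and set
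  \[
    \theta_0:=\frac{c_{s_1}w_1+\dots+c_{s_r}w_r}{w_1+\dots+w_r}.
  \]
  By Proposition \ref{prop:shtuka}(2) this is a unit outside $F\cup\{\infty\}$. Over $s_i$ the functions $w_j/w_i$ with $j\neq i$ vanish, so $\theta_0$ takes the value $c_{s_i}\in\F_q^\times$ there. Now take $\theta=\theta_0^{q^m}$ with $m$ large.
\end{proof}

\section{Coherent cohomology of the tame tower}
\label{sec:cohomology}

Let $X$ be a projective curve over $k$, and let $R\subseteq X$ be finite with $|R|\geq 3$. We now prove Theorem \ref{thm:intro-vanishing} and use it to construct functions with very small poles.

We recall some facts on the Cartier operator $C$ on rational differential forms, cf.\ \cite{Ser}. It is additive, it commutes with separable pullback, and its kernel consists of the exact forms. It satisfies
\[
  C(f^p\omega)=fC(\omega),\qquad \Res_z(C\omega)^p=\Res_z(\omega),\qquad \nu_z(C\omega)\geq \nu_z(\omega)/p.
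\]
Call $\omega$ \emph{nilpotent} if some power of $C$ kills it. The nilpotent forms are a $k$-vector space. Under Serre duality, $C$ is adjoint to the Frobenius on $H^1(X,\calO_X)$. Hence a holomorphic form is nilpotent if it is orthogonal to all Frobenius-fixed classes. By Artin--Schreier theory, each of these classes vanishes on some finite \'etale cover of $X$.

The key point is that nilpotence can be destroyed by an arbitrarily small twist.

\begin{lemma}
  \label{lem:twist}
  Let $\omega\neq 0$ be a holomorphic form on $X$, and let $\eps>0$. Then some $R$-cover carries a function $\sigma$, regular outside $R$ and with $\nu(\sigma)\geq-\eps$ over $R$, such that $\sigma\omega$ is not nilpotent.
\end{lemma}
\begin{proof}
  Let $u$ be as in Corollary \ref{cor:units}(1), and let $z$ be a pole of $u$ of order prime to $p$. Then $\rho:=-\nu_z(\omega)/\nu_z(u)$ is a positive element of $\Z_{(p)}$. The numbers $p^n/m$ with $p\nmid m$ are dense in $\R_{>0}$. Choose one for which $\alpha:=\rho-p^n/m$ satisfies $|\alpha\,\nu(u)|\leq \eps/2$ at all points over $R$. On an $R$-cover $Z$ obtained by extracting a root of $u$, set
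  \[
    \omega_1:=u^\alpha\omega,\qquad \lambda:=(u^{1/m})^{p^n}.
  \]
  Both $\lambda$ and $\lambda-1=(u^{1/m}-1)^{p^n}$ are units outside $R$. Over $z$ we have $\nu(\lambda\omega_1)=0$. So $\lambda\omega_1$ has a simple pole there, and hence a non-zero residue. If $\omega_1$ is not nilpotent, we take $\sigma=u^\alpha$. Assume from now on that it is nilpotent.

  Choose a model of $Z$ over a finite field $\F_q$ over which $\lambda$, $\omega_1$ and the points of $R_Z$ are defined. Let $W$ be the finite $\F_q$-vector space of forms on this model which are regular outside $R_Z$ and have poles of order at most $N$. We take $N$ so large that $W$ contains $\omega_1$, $\lambda\omega_1$, and $\lambda\eta$ for every $\eta\in W$ with at most simple poles. As $W$ is finite and stable under $C$, some power $\Pi:=C^d|_W$ is $\F_q$-linear and idempotent. Its image $\Lambda$ consists of forms with at most simple poles, so we can define
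  \[
    A\colon \Lambda\to\Lambda,\quad \eta\mapsto\Pi(\lambda\eta).
  \]
  We have $\Pi(\omega_1)=0$ by nilpotence, while $b:=\Pi(\lambda\omega_1)$ is non-zero because it has a non-zero residue. A non-zero vector cannot be killed both by a power of $A$ and by a power of $A-1$. Thus there is an $a\in\{0,1\}$ with $(A-a)^ib\neq 0$ for all $i\geq 0$.

  Let $Q=p^{dj}$ with $j\geq 1$, and adjoin a root $\tau$ of $\tau^{Q-1}=(\lambda-a)^{-1}$. This defines an $R$-cover. From $\tau=\tau^Q(\lambda-a)$ we get $C^{dj}(\tau\eta)=\tau\, C^{dj}((\lambda-a)\eta)$ for every form $\eta$. Therefore
  \[
    C^{dj(i+1)}(\tau\omega_1)=\tau\,(A-a)^ib\neq 0
  \]
  for all $i\geq 0$. If $j$ is large, then $|\nu(\tau)|\leq\eps/2$ over $R$, and $\sigma:=\tau u^\alpha$ has the required properties.
\end{proof}

Fix $\eps>0$. For an $R$-cover $\pi\colon Z\to X$ let $\calL_Z=\calO_Z(\lfloor\eps\,\pi^\ast R\rfloor)$ be the sheaf of functions which are regular outside $R$ and satisfy $\nu\geq-\eps$ over $R$. Pullback of functions preserves these conditions. The following colimit is taken over the $R$-covers whose function fields lie in a fixed separable closure of $k(X)$.

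\begin{theorem}
  \label{thm:vanishing}
  We have $\varinjlim_Z H^1(Z,\calL_Z)=0$.
\end{theorem}
\begin{proof}
  Let $\phi$ be a linear form on the colimit. By Serre duality it is given by forms $\omega_Z\in H^0(Z,\Omega_Z\otimes\calL_Z^{-1})$ with $\Tr_{Z'/Z}(\omega_{Z'})=\omega_Z$. We must show that all $\omega_Z$ vanish.

  Let $\sigma\in H^0(Z,\calL_Z)$, so that $\sigma\omega_Z$ is holomorphic. If $\xi\in H^1(Z,\calO_Z)$ is fixed by Frobenius, then $\xi$, and hence $\sigma\xi\in H^1(Z,\calL_Z)$, vanishes on an \'etale cover. Thus
  \[
    \langle\xi,\sigma\omega_Z\rangle=\phi(\sigma\xi)=0.
  \]
  It follows that $\sigma\omega_Z$ is nilpotent.

  Next let $Z'\to Z$ be a Galois $R_Z$-cover with group $G$, and let $\sigma\in H^0(Z',\calL_{Z'})$. This space is stable under $G$. By the previous paragraph, $\sigma\cdot\gamma(\omega_{Z'})=\gamma(\gamma^{-1}(\sigma)\,\omega_{Z'})$ is nilpotent for each $\gamma\in G$. Summing over $G$ shows that $\sigma\omega_Z$ is nilpotent. As $Z'$ and $\sigma$ were arbitrary, Lemma \ref{lem:twist}, applied to $(Z,R_Z)$, gives $\omega_Z=0$.
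\end{proof}

\begin{corollary}
  \label{cor:ML}
  Let $\eps>0$.
  \begin{enumerate}
  \item Let $\eta_x\in K_x$ be given for all $x\in X$, with $\eta_x\in\widehat{\calO}_x$ for almost all $x$. Then some $R$-cover carries a function $h$ such that $\nu(h-\eta_x)\geq 0$ over each $x\notin R$, and $\nu(h-\eta_x)\geq-\eps$ over each $x\in R$.
  \item Let $\omega\neq 0$ be exact and regular outside $R$. Then on some $R$-cover we have $\omega=dy$, with $y$ regular outside $R$, such that over each $r\in R$
    \[
      \nu(y)\geq-\eps\ \text{ if }\nu_r(\omega)>0,\qquad \nu(y)=\nu_r(\omega)\ \text{ if }\nu_r(\omega)<-\eps.
    \]
  \end{enumerate}
\end{corollary}
\begin{proof}
  Part (1) is Theorem \ref{thm:vanishing} in the adelic description of $H^1$. For (2), write $\omega=dy_0$. Collecting the terms with exponent divisible by $p$ in a Laurent expansion at $x$ gives $y_0=\eta_x^p+y_x$ with $\nu_x(y_x)=\nu_x(\omega)$. Apply (1) with $\eps/p$ and set $y:=y_0-h^p$. Then $y=y_x+(\eta_x-h)^p$ over $x$, and the claim follows.
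\end{proof}

The next result allows us to prescribe long jets, up to their constant terms, by functions whose poles are arbitrarily small. It matters here that $R$-covers are unramified at the points where the jets are given.

\begin{proposition}
  \label{prop:jets}
  Let $\omega\neq 0$ be a holomorphic exact form on $X$, let $F\subseteq X\setminus R$ be finite, let $\eta_s\in\widehat{\calO}_s$ for $s\in F$, and let $\eps>0$. Then some $R$-cover carries a function $h$, regular outside $R$ and with $\nu(h)\geq-\eps$ over $R$, such that for each $z$ over $s\in F$ there is a constant $c_z\in k$ with
  \[
    \nu_z(h-\eta_s-c_z)\geq \nu_s(\omega).
  \]
\end{proposition}
\begin{proof}
  Put $m_s:=\nu_s(\omega)$. Choose $n\geq 1$ with $p^n\geq m_s$ for all $s\in F$, and set $\delta:=\eps/(2p^n)$. By Corollary \ref{cor:ML}(2) we have $\omega=dy$ on some $R$-cover, with $y$ regular outside $R$ and $\nu(y)\geq-\delta$ over $R$.

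  Let $z$ lie over $s\in F$, with uniformizer $t$. As $dy\neq 0$, we can write $\eta_s=\sum_{j=0}^{p-1}a_{j,z}^py^j$ with $a_{j,z}\in K_z$. By Corollary \ref{cor:ML}(1), a further $R$-cover carries functions $b_j$ which are regular outside $R\cup F$, satisfy $\nu(b_j)\geq-\delta$ over $R$, and have the same polar parts as the $a_{j,z}$ over $F$. Set $h_0:=\sum b_j^py^j$. Then $\nu(h_0)\geq-2p\delta$ over $R$. Over $z$ the series
  \[
    \eta_s-h_0=\sum_j(a_{j,z}-b_j)^py^j
  \]
  is integral, so $h_0$ is regular outside $R$. The differential of this series is an integral multiple of $\omega$. Therefore
  \[
    \eta_s\equiv h_0+\eta_1^p \pmod{t^{m_s}}
  \]
  for an integral series $\eta_1$, which depends on the point of the cover.

  Repeat the construction, with the same $y$, for the series $\eta_1$ at all points over $F$, and so on. After $n$ steps we have
  \[
    \eta_s\equiv h_0+h_1^p+\dots+h_{n-1}^{p^{n-1}}+\eta_n^{p^n}\pmod{t^{m_s}}.
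  \]
  All the covers are unramified over $F$, so $\eta_n\in k[[t]]$, and $\eta_n^{p^n}$ is constant modulo $t^{m_s}$. Thus $h:=\sum_{i<n}h_i^{p^i}$ works.
\end{proof}

\section{Exact differentials without zeros}
\label{sec:exact}

Let $U=X\setminus S$ be an affine hyperbolic curve over $k$. We will show that some tame cover of $U$ has a nowhere vanishing exact differential. For a form $\omega\neq 0$ which is regular on $U$, set
\[
  M(\omega):=\chi(U)-\deg\dv(\omega|_U)=\sum_{s\in S}\nu_s(\omega).
\]
Replacing $X$ by an $S$-cover of degree $d$ multiplies $M(\omega)$ by $d$.

Here and in Section \ref{sec:maps} we write down polynomials which depend on a power $q$ of $p$, and finitely many constants $\beta_z\in k^\times$. The coefficients of the polynomials and the $\beta_z$ will not depend on $q$. The phrase ``for large $q$'' means: for all sufficiently large powers $q$ of $p$ such that $\F_q$ contains the $\beta_z$.

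The following proposition removes a small set of zeros without creating new ones.

\begin{proposition}
  \label{prop:remove}
  Let $\omega\neq 0$ be exact and regular on $U$. Let $D\neq 0$ be an effective divisor on $U$ whose multiplicity at each point $P$ of its support equals $\ord_P(\omega)$ and is less than $p$. Assume that $5\deg D\leq M(\omega)$. Then some $S$-cover carries an exact form whose divisor over $U$ is the pullback of $\dv(\omega|_U)-D$.
\end{proposition}
\begin{proof}
  \emph{Step 1: Normalization.} The hypotheses are stable under $S$-covers, so we may assume that $|S|\geq 4$ and $n:=\deg D>2p$. Fix $s\in S$ and put $R:=S\setminus\{s\}$. Choose integers $\kappa$ and $m$ with
  \[
    p\mid\kappa,\quad \tfrac32n<\kappa<2n,\qquad m\equiv\nu_s(\omega)\bmod p,\quad 2\kappa<m\leq 2\kappa+p.
  \]
  Then $m<5n\leq M(\omega)$. We use Corollary \ref{cor:units}(2) three times, passing to $R$-covers without changing notation.

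  First, we multiply $\omega$ by the $p$-th power of a unit over $U$, so that $\nu(\omega)=m$ over $s$ and $\nu(\omega)$ is close to $(M(\omega)-m)/|R|>0$ over $R$. The form $\omega$ is now holomorphic and still exact.

  Next, we choose functions $f$ and $\lambda$ whose divisors outside $R$ are the pullbacks of $D-\kappa s$ and $-\kappa s$. Over $R$ we take $\nu(f)$ close to $(\kappa-n)/|R|$ and $\nu(\lambda)$ close to $\kappa/|R|$. As $2(\kappa-n)<\kappa<3(\kappa-n)$, we can arrange that for some $\eps>0$
  \begin{equation}
    \label{eq:window}
    2\nu(f)<\nu(\lambda)<3\nu(f)-\eps\quad\text{at all points over }R.
  \end{equation}
  In particular, $\nu(f)>\eps$ over $R$.

  \emph{Step 2: An auxiliary function.} We claim that some $R$-cover carries a function $x$ such that
  \begin{enumerate}
  \item[(a)] $x\omega$ is exact,
  \item[(b)] $c:=x-1/f$ is regular outside $R$,
  \item[(c)] $\nu(x)\geq-\eps$ over $R$,
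  \item[(d)] $x(z)\neq 0$ and $\nu_z(x-x(z))=2\kappa$ for all $z$ over $s$.
  \end{enumerate}
  By Corollary \ref{cor:ML}(2), write $\omega=dy$ with $y$ regular outside $R$ and $\nu(y)\geq-\eps/(2p)$ over $R$. Let $P$ be a point over $D$, of multiplicity $e<p$, with uniformizer $t$. The form $\omega/f=\sum_{i\geq0}c_it^i\,dt$ is regular at $P$. Its truncation to the terms with $i<e$ is exact, and differs from $\omega/f$ by an integral multiple of $\omega$. So there is an $x_P\in 1/f+\widehat{\calO}_P$ such that $x_P\,dy$ is exact. This means that
  \[
    x_P=\sum_{j=0}^{p-2}a_{j,P}^p\,y^j\quad\text{with }a_{j,P}\in K_P.
  \]
  By Corollary \ref{cor:ML}(1) we find functions $b_j$ which have the same polar parts as the $a_{j,P}$, are regular elsewhere outside $R$, and satisfy $\nu(b_j)\geq-\eps/(2p)$ over $R$. Then $x_1:=\sum_{j\leq p-2}b_j^py^j$ satisfies (a), (b) and (c).

  Let $z$ lie over $s$, with uniformizer $t$. There $dx_1$ is an integral multiple of $\omega$, so $x_1\equiv\eta_z^p\bmod t^m$ for some $\eta_z\in\widehat{\calO}_z$. Proposition \ref{prop:jets} gives a function $h$, regular outside $R$ and with $\nu(h)\geq-\eps/p$ over $R$, which over each such $z$ is congruent modulo $t^m$ to $\eta_z-t^{2\kappa/p}$ plus a constant. Then $x_1-h^p$ is congruent to $t^{2\kappa}$ plus a constant. As $m>2\kappa$, the sum $x$ of $x_1-h^p$ and a general constant satisfies (a)--(d).

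  \emph{Step 3: The equation.} The function $\mu:=\lambda/f$ is a unit over $s$. For $z$ over $s$, let $\beta_z\in k^\times$ be the value at $z$ of
  \[
    \frac{\mu}{f^2\,(x(z)-x)},
  \]
  which is a unit at $z$ by (d). Apply Corollary \ref{cor:units}(3) to the present cover. On an $S$-cover we obtain a $p$-th power $\theta$ which is a unit outside $R$ and satisfies
  \[
    \nu\bigl(\theta-x(z)/\beta_z\bigr)>2\kappa\quad\text{over each such }z.
  \]
  For a power $q$ of $p$, set $\Delta(T):=\theta T^q-x$ and
  \[
    \Psi(T):=\lambda\,(\theta T^q-c)^2-T\,f\Delta(T).
  \]
  Note that $f\Delta=f\cdot(\theta T^q-c)-1$. Hence the coefficients of $\Psi$ are regular over $U$, and the leading coefficient $\lambda\theta^2$ is a unit there. Moreover $\Psi'=-f\Delta$. If $\Psi$ and $f\Delta$ had a common root at some point over $U$, then $\theta T^q-c$ would vanish at this root, giving $f\Delta=-1$, a contradiction.

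  So the splitting field of $\Psi$ is \'etale over $U$, and for a root $b$ of $\Psi$ the function $f\Delta(b)$ is a unit over $U$. The form
  \[
    \Delta(b)\,\omega=\theta b^q\omega-x\omega
  \]
  is exact by (a), as $\theta b^q$ is a $p$-th power. Over $U$ it has the same divisor as $\omega/f$. It remains to show that, for large $q$, the splitting field is tamely ramified over $S$.

  \emph{Step 4: Tameness over $R$.} Fix a point over $R$ and put $\gamma=\nu(f)$, $\ell=\nu(\lambda)$, $\tau=\nu(\theta)$. By (c) and $\gamma>\eps$ we have $\nu(c)=-\gamma$. The terms of $\Psi$ are as follows.
  \[
    \begin{array}{l|ccccc}
      \text{exponent} & 0 & 1 & q & q+1 & 2q\\ \hline
      \text{coefficient} & \lambda c^2 & fx & -2\lambda\theta c & -f\theta & \lambda\theta^2\\
      \text{valuation} & \ell-2\gamma & \geq\gamma-\eps & \geq \ell-\gamma+\tau & \gamma+\tau & \ell+2\tau
    \end{array}
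  \]
  Let $q\to\infty$. The segment joining the points with exponents $0$ and $q+1$ has heights tending to $\ell-2\gamma$ at $1$, and to $\gamma+\tau$ at $q$. The segment joining the points with exponents $0$ and $2q$ has height tending to $\ell-\gamma+\tau$ at $q+1$. By \eqref{eq:window} we have $\ell-2\gamma<\gamma-\eps$ and $\gamma<\ell-\gamma$. Thus, for large $q$, the Newton polygon has its vertices at $0$, $q+1$ and $2q$, and the other two points lie strictly above it. The edges have lengths $q+1$ and $q-1$, so Lemma \ref{lem:newton} applies.

  \emph{Step 5: Tameness over $s$.} Fix a point over one of the points $z$ of Step 3. Write $\beta=\beta_z$ and $\Delta_0:=\theta\beta-x$. By the choice of $\theta$, the function $\Delta_0$ agrees with $x(z)-x$ up to terms of valuation $>2\kappa$. So $\nu(\Delta_0)=2\kappa$. We have $\Psi/f=\mu(\Delta+1/f)^2-T\Delta$, and $\beta^q=\beta$ gives
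  \[
    \Psi(\beta+H)/f=e_0-\Delta_0H+\theta\bigl(2\mu(\Delta_0+1/f)-\beta\bigr)H^q-\theta H^{q+1}+\mu\theta^2H^{2q},
  \]
  where $e_0:=\mu(\Delta_0+1/f)^2-\beta\Delta_0$. The element $e_0$ does not depend on $q$, and $\nu(e_0)>2\kappa$ by the definition of $\beta$. For large $q$ we therefore have
  \[
    \nu(e_0)-2\kappa>2\kappa/(q-1).
  \]
  The last three coefficients are units. Hence the edges of the Newton polygon lie over $[0,1]$, $[1,q]$ and $[q,2q]$, except that the first one is replaced by the root $H=0$ if $e_0=0$. The third edge is horizontal, and its residual polynomial is a non-zero constant times $\mu(z)\theta(z)H^q-H-\beta$, which is separable. Lemma \ref{lem:newton} applies to all edges, and the proof is complete.
\end{proof}

Removing zeros increases $M(\omega)$, so the proposition can be iterated.

\begin{theorem}
  \label{thm:exact}
  Some $S$-cover of $X$ carries an exact form which has neither zeros nor poles over $U$.
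\end{theorem}
\begin{proof}
  We may assume $|S|\geq 3$. As $\Pic^0_X(k)$ is torsion, there is a non-constant function $u$ whose divisor is supported at two points of $S$. After extracting $p$-th roots, we may assume that $\omega:=du$ is non-zero. We have $\nu_s(du/u)\geq 0$ for all $s\in S$, with strict inequality at a third point. As $\sum_{s\in S}\nu_s(u)=0$, we get $M(\omega)>0$.

  By Corollary \ref{cor:units}(2) we may pass to an $S$-cover and divide $\omega$ by a $p$-th power, so that it remains regular on $U$ and all its zeros on $U$ have multiplicity less than $p$. This preserves $M(\omega)>0$. After a further $S$-cover we have $M(\omega)\geq 5p$.

  Write $\dv(\omega|_U)=\sum_{j=1}^Ne_jP_j$ with distinct points $P_j$. Suppose that $i\leq N$, and that an $S$-cover of degree $d$ carries an exact form $\omega_i$ whose divisor over $U$ is the pullback of $\sum_{j\geq i}e_jP_j$. On this cover $M(\omega_i)\geq 5pd$, while the pullback $D$ of $e_iP_i$ has degree less than $pd$. Proposition \ref{prop:remove} then yields $\omega_{i+1}$. Starting from $\omega_1=\omega$, we arrive at the desired form $\omega_{N+1}$.
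\end{proof}

\section{Tame maps to the projective line}
\label{sec:maps}

Let $U=X\setminus S$ be an affine hyperbolic curve over $k$. We pass from Theorem \ref{thm:exact} to Theorem \ref{thm:intro} by improving a function in three stages.

\begin{definition}
  A function $x$ on an $S$-cover $Z$ is \emph{admissible} if it is regular over $U$, its differential has no zero over $U$, and $x\colon Z\to\PP^1$ is everywhere tamely ramified.
\end{definition}

Admissible functions remain admissible on further $S$-covers.

\begin{lemma}
  \label{lem:admissible}
  Some $S$-cover carries an admissible function with at least two distinct poles.
\end{lemma}
\begin{proof}
  By Theorem \ref{thm:exact} we may assume that $X$ carries an exact form $\omega$ without zeros or poles on $U$. We may also assume that $|S|\geq 4$ and $\chi:=\chi(U)\geq p+4$. Fix $s\in S$ and put $R:=S\setminus\{s\}$. Choose $m'\equiv\nu_s(\omega)\bmod p$ with $\chi-p\leq m'<\chi$, and set $m:=m'+2p>\chi$. As $m'\geq 4$, we have $pm'\geq m$. Since $p\nmid m$, in fact $pm'>m$.

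  By \eqref{eq:degree} and Corollary \ref{cor:units}(2), we can multiply $\omega$ on an $R$-cover by $p$-th powers of units over $U$ to get exact forms $\omega',\omega''$ with
  \[
    \nu(\omega')=m',\ \ \nu(\omega'')=m\ \text{ over }s,\qquad \nu(\omega')>0>\nu(\omega'')\ \text{ over }R.
  \]
  By Corollary \ref{cor:ML}(2) we have $\omega''=dx_1$ on a further $R$-cover, with $x_1$ regular outside $R$ and $\nu(x_1)=\nu(\omega'')$ over $R$. At each $z$ over $s$ there is an $\eta_z\in\widehat{\calO}_z$ with $\nu_z(x_1-\eta_z^p)=m$.

  Apply Proposition \ref{prop:jets} to the holomorphic form $\omega'$ and the $\eta_z$, with $\eps$ so small that the resulting function $h$ satisfies $\nu(h^p)>\nu(x_1)$ over $R$. Set $x:=x_1-h^p$, so that $dx=\omega''$. Over $R$ the function $x$ has poles, with $\nu(x)=\nu(\omega'')\in\Z_{(p)}^\times$. At a point $z$ over $s$ we have $\nu_z(x-x(z))=m$, because $pm'>m$. Hence $x$ is admissible.
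\end{proof}

\begin{lemma}
  \label{lem:unit}
  Some $S$-cover carries an admissible function which is a unit over $U$.
\end{lemma}
\begin{proof}
  We may assume that the function $x$ of Lemma \ref{lem:admissible} lives on $X$. Let $R\subseteq S$ be its set of poles, and put $F:=S\setminus R$. Adding a constant, we may assume $x(s)\neq 0$ for $s\in F$. Set $m_s:=\nu_s(x-x(s))$. By \eqref{eq:degree}, applied to $dx$,
  \[
    \sum_{s\in F}m_s+\sum_{r\in R}\nu_r(x)=\chi(U)>0.
  \]
  So Corollary \ref{cor:units}(2) gives a function $a$ on an $R$-cover whose divisor outside $R$ is the pullback of $\sum m_ss$, and with $\nu(a)<\nu(x)$ over $R$. For $z$ over $s\in F$, let $\beta_z\in k^\times$ be the value at $z$ of $a/(x(z)-x)$. By Corollary \ref{cor:units}(3), choose a $p$-th power $\theta$ which is a unit outside $R$, with $\nu(\theta-x(z)/\beta_z)>m_s$ over each such $z$. Consider
  \[
    P(T):=aT+xT^q-\theta T^{q^2}.
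  \]
  Its roots form an $\F_q$-vector space of dimension two. As $a$ and $\theta$ are units over $U$, the splitting field is \'etale over $U$, and all non-zero roots are units over $U$.

  We claim that for large $q$ the splitting field is tamely ramified. Over $R$ we have
  \[
    \nu(x)>\nu(a)+\frac{\nu(\theta)-\nu(a)}{q+1},
  \]
  so the Newton polygon is a single edge of length $q^2-1$, to which Lemma \ref{lem:newton} applies. Now work over a point $z$ as above, and write $\beta=\beta_z$. The edge over $[1,q]$ gives $q-1$ roots of positive valuation in a tame extension. Choose $\xi_0\in k$ with $\xi_0^{q-1}=\beta$. Then
  \[
    P(\xi_0)=\xi_0\,(a+x\beta-\theta\beta^2).
  \]
  The second factor does not depend on $q$, and it has valuation $>m_s$ by the choice of $\beta$ and $\theta$. For large $q$, the polynomial $P(\xi_0+H)=P(\xi_0)+P(H)$ therefore has an edge over $[0,1]$ belonging to a root of positive valuation, or else it has the root $0$. So $P$ has a root of valuation $0$ in a tame extension. Together with the previous roots it spans the space of all roots, and the claim follows.

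  Let $\xi,\xi'$ be a basis of the roots, and put $u:=\xi/\xi'$. Then $u-c$ is a unit over $U$ for every $c\in\F_q$. Adjoin $\alpha$ with $\alpha^{q-1}=a$. For any root $\xi$ of $P$, the function $\zeta=\xi/\alpha$ satisfies
  \[
    \zeta+x\zeta^q-\theta a^q\zeta^{q^2}=0.
  \]
  As $\theta$ is a $p$-th power, this gives $d\zeta=-\zeta^q\,dx$. It follows that
  \begin{equation}
    \label{eq:du}
    \frac{du}{u^q-u}=-\frac{(\xi')^{q-1}}{a}\,dx.
  \end{equation}
  In particular, $du$ has no zero over $U$.

  It remains to see that $u$ is tamely ramified at each point over $S$. A change of basis alters $u$ by an automorphism of $\PP^1$, so we may choose the basis separately at each point. Over $F$, choose $\xi'$ of valuation $0$. The right hand side of \eqref{eq:du} then has a simple pole, and hence a non-zero residue. Pullback along $u$ multiplies residues by the ramification index, so this index is prime to $p$.

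  Over $R$, consider the polynomial
  \[
    \frac{P(\xi'T)}{a\xi'}=T+A_1T^q-A_2T^{q^2}.
  \]
  Its set of roots is $\F_q+\F_qu$, so $A_1,A_2\in k(u)$. Hence
  \[
    j:=A_1^{q+1}/A_2=x^{q+1}/(\theta a^q)
  \]
  lies in $k(u)$. Now $\nu(j)\equiv\nu(x)\not\equiv 0$ modulo $p\Z_{(p)}$. Thus $j$ is tamely ramified over $R$, and so is $u$.
\end{proof}

The last stage makes the map finite.

\begin{theorem}
  \label{thm:main}
  There is a tame cover $V\to U$ such that $V$ is also a tame cover of $\PP^1\setminus\{0,1,\infty\}$.
\end{theorem}
\begin{proof}
  We may assume that the unit $u$ of Lemma \ref{lem:unit} lives on $X$. Let $R\subseteq S$ be its set of zeros and poles, and put $F:=S\setminus R$. The integers $\nu_r(u)$ for $r\in R$, and $m_s:=\nu_s(u-u(s))$ for $s\in F$, are prime to $p$. We have $\sum_{r\in R}\nu_r(u)=0$, and \eqref{eq:degree} applied to $du/u$ gives $\sum_{s\in F}m_s=\chi(U)>0$.

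  By Corollary \ref{cor:units}(2), an $R$-cover carries a function $a$ whose divisor outside $R$ is the pullback of $\sum m_ss$, and with $\nu(a)<\nu(u)$ over $R$. For $z$ over $s\in F$, let $\beta_z\in k^\times$ be the value at $z$ of $(u(z)-u)/a$. By Corollary \ref{cor:units}(3), choose a $p$-th power $\theta$ which is a unit outside $R$, with $\nu(\theta-u(z)/\beta_z)>m_s$ over each such $z$. For large $q$, let $Z$ be the cover obtained by adjoining $\alpha$ and $y$ with
  \[
    \alpha^{q-1}=a/\theta,\qquad y^q-y=w:=\frac{u}{a\alpha}.
  \]
  It is \'etale over $U$, and $w$ is a unit over $U$. So $y$ avoids $\PP^1(\F_q)$ over $U$. Moreover
  \begin{equation}
    \label{eq:w}
    w^{q-1}=u^{q-1}\cdot\theta a^{-q},
  \end{equation}
  where the last factor is a $p$-th power. Hence $dy=-dw=-w\,du/u$, and this form has no zero over $U$.

  Over $R$ we have $\nu(w)=\nu(u)-\nu(a)-\nu(\alpha)$. This is positive for large $q$, since $\nu(\alpha)$ tends to $0$. So the equation for $y$ splits locally, and $Z\to X$ is tamely ramified there. At a point $z'$ over $R$ we have $y(z')\in\F_q$ and $\nu(y-y(z'))=\nu(w)$. By \eqref{eq:w} this is congruent to $\nu(u)$ modulo $p$, so $y$ is tamely ramified at $z'$.

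  Now work over a point $z$ lying over $s\in F$, and write $\beta=\beta_z$. The function $\alpha y$ is a root of $G(T):=\theta T^q-aT-u$, and
  \[
    G(\beta+H)=\theta H^q-aH+(\theta\beta-a\beta-u).
  \]
  The constant term does not depend on $q$, and it has valuation $>m_s$ by the choice of $\beta$ and $\theta$. For large $q$ the edges of the Newton polygon thus lie over $[0,1]$ and $[1,q]$, the first being replaced by the root $0$ if the constant term vanishes. By Lemma \ref{lem:newton}, $Z\to X$ is tamely ramified over $s$. By \eqref{eq:w} we have $\nu(w)=-qm_s/(q-1)$, so $\nu(y)=-m_s/(q-1)$. Thus $y$ has a tamely ramified pole at every point over $F$.

  We have shown that $Z$ is an $S$-cover, that $y^{-1}(\PP^1(\F_q))=S_Z$, and that $y$ makes $V:=Z\setminus S_Z$ a tame cover of $\PP^1\setminus\PP^1(\F_q)$. Then $y^{q-1}$ makes $V$ a tame cover of $\PP^1\setminus\{0,1,\infty\}$.
\end{proof}

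\section{Tame isogeny classes}
\label{sec:classes}

For a curve $U$ over $k$, let $\pi_1^t(U)$ be its tame fundamental group and $\widetilde{U}^t$ its tame universal cover, i.e., the limit of its pointed tame covers. In this final section we record what Theorem \ref{thm:main} says about these objects, and about curves over larger fields.

\begin{corollary}
  \label{cor:common}
  Let $U$ and $U'$ be affine hyperbolic curves over $k$.
  \begin{enumerate}
  \item $U$ and $U'$ are tamely isogenous.
  \item Their tame universal covers are isomorphic as $k$-schemes.
  \item $\pi_1^t(U)$ and $\pi_1^t(U')$ have isomorphic open subgroups.
  \end{enumerate}
\end{corollary}
\begin{proof}
  Let $V$ and $V'$ be given by Theorem \ref{thm:main}, and let $W$ be a connected component of their fiber product over $\PP^1\setminus\{0,1,\infty\}$. Tame ramification is stable under base change and composition, so $W$ is a tame cover of both $U$ and $U'$. Then $\widetilde{W}^t$ is a tame universal cover of both curves, and $\pi_1^t(W)$ is open in both groups.
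\end{proof}

The sign of $\chi$ is invariant under tame isogeny. The affine curves over $k$ therefore fall into exactly three tame isogeny classes, represented by $\mathbb{A}^1$, $\mathbb{G}_m$ and $\PP^1\setminus\{0,1,\infty\}$.

The ground field cannot be enlarged. In fact, we obtain the following characterization in the spirit of Belyi's theorem.

\begin{theorem}
  \label{thm:characterization}
  Let $K$ be an algebraically closed field containing $k$, and let $U$ be an affine hyperbolic curve over $K$. Then $U$ is the base change of a curve over $k$ if and only if it is tamely isogenous to $\PP^1_K\setminus\{0,1,\infty\}$.
\end{theorem}
\begin{proof}
  One implication follows from Theorem \ref{thm:main} by base change. Conversely, let $W$ be a tame cover of both $U$ and $\PP^1_K\setminus\{0,1,\infty\}$. Passing to the Galois closure over $U$, we may assume that $U=W/G$ for a finite group $G$. The tame fundamental group of a curve does not change under an extension of algebraically closed fields, cf.\ \cite{Lan}. Hence $W\cong W_0\otimes_kK$ for a tame cover $W_0$ of $\PP^1_k\setminus\{0,1,\infty\}$. As $W_0$ is hyperbolic, the automorphisms of its compactification which preserve the boundary form a finite group scheme over $k$. So the action of $G$ is defined over $k$, and $U\cong(W_0/G)\otimes_kK$.
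\end{proof}

\end{document}
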